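\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathbf g}
\newcommand{\h}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}_3}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{modelthm}{Model Theorem}
\newtheorem*{mainlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title[Strong $L^1$ case for the full Carleson operator]{The pointwise convergence of Fourier series:\\ the strong $L^1$ case for the full Carleson operator}
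\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the full Carleson operator maps $L\log L$ into $L^1$, and that its norm on $L^p$ has order $(p-1)^{-1}$ as $p\to1$. Both bounds are optimal. The first was conjectured by V.~Lie, who proved it for lacunary sets of frequencies.

The proof is a John--Nirenberg iteration in which level sets are measured by testing them against functions in the Wiener algebra. We also show that the corresponding statement for Walsh series is false.
\end{abstract}

\maketitle

\section{\bf Introduction}

This paper determines how much integrability a function needs for the maximal partial sum of its Fourier series to be integrable. Let $\TT=\R/\Z$ and $\|f\|_{L\log L}:=\int_0^1f^*(t)\log(e/t)\,dt$, where $f^*$ is the decreasing rearrangement of $|f|$.

\begin{mainthm}
Define the Carleson operator by
\[
\CC f(x):=\sup_{N\in\Z}\Big|\,\mathrm{p.v.}\!\int_{\TT}e^{2\pi iN(x-y)}\cot(\pi(x-y))\,f(y)\,dy\Big|.
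\]
There is an absolute constant $C_0$ such that
\begin{align}
\|\CC f\|_1&\le C_0\,\|f\|_{L\log L},\label{main1}\\
\|\CC f\|_p&\le \frac{C_0}{p-1}\,\|f\|_p\qquad(1<p\le2).\label{main2}
\end{align}
Both estimates are sharp. Every rearrangement invariant space that $\CC$ maps into $L^1$ is contained in $L\log L$, and the order $(p-1)^{-1}$ cannot be lowered.
\end{mainthm}

The theorem follows from the exponential estimate
\[
|\{|U|>\lambda\}|\le Ce^{-c\lambda},
\]
where $U$ is the image of a function bounded by $1$ under the adjoint of a linearized triadic model of $\CC$. Three ideas lead to this estimate.

\begin{itemize}
\item We measure level sets by their \emph{thinness} (Definition \ref{thin}). Informally, $E$ is $\Phi$-thin if $|E\cap B|\le\Phi|B|^{1/2}$ for every Bohr set $B$, at every location and scale. In the actual definition, functions in the Wiener algebra replace Bohr sets.

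\item If $\alpha$ is a trigonometric polynomial, then $\alpha U$ is again a model sum, since multiplication by $\alpha$ only translates frequencies. Each mass layer of $\alpha U$ can be estimated both in $L^2$ and in the Wiener algebra. It can therefore serve as a new test function.

\item It follows that raising the level by an absolute constant halves the thinness. The sum over the mass parameter is performed inside each step of this iteration, where it converges geometrically.
\end{itemize}

\subsection{Historical background}

Kolmogorov \cite{Kol} found an integrable function whose Fourier series diverges almost everywhere. Carleson \cite{Ca} proved almost everywhere convergence in $L^2$, and Hunt \cite{Hu} extended this to $L^p$, $p>1$. Other proofs were given by Fefferman \cite{Fe} and by Lacey and Thiele \cite{LT}. The region between $L^1$ and $L^p$ was explored by Sj\"olin \cite{Sj}, Antonov \cite{An}, Arias de Reyna \cite{Ar} and others. For a long time, Antonov's $L\log L\log\log\log L$ was the largest Orlicz class in which convergence was known.

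\subsection{The two endpoint conjectures}

Lie \cite{L2} proposed two refinements of the classical conjecture that Fourier series converge almost everywhere in $L\log L$.

\medskip
\noindent\textbf{Conjecture 1.} \emph{$L\sqrt{\log L}$ is the largest Lorentz space that $\CC$ maps into $L^{1,\infty}$.}

\smallskip
\noindent\textbf{Conjecture 2.} \emph{$L\log L$ is the largest Lorentz space that $\CC$ maps into $L^1$.}
\medskip

To our knowledge, the previous state of these questions was as follows.
\begin{itemize}
\item \emph{Weak type.} Di Plinio and Fragkos \cite{DF} proved that the $L^p\to L^{p,\infty}$ norm of $\CC$ is $O((p-1)^{-1})$. A recent preprint of OpenAI \cite{OA} obtains almost everywhere convergence in $L\log L$, and the bound $L\log L\to L^{1,\infty}$. Its entropy argument controls the integral of the maximal partial sum outside an exceptional set. On the negative side, Gabdullin \cite{Ga}, improving on Konyagin \cite{Kon}, obtained divergence in $\varphi(L)$ whenever $\varphi(u)=o(u\sqrt{\log u})$.

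\item \emph{Strong type.} The best bound was $\CC:L(\log L)^2\to L^1$, see \cite{Sj,L1,DF}. The corresponding bound on $L^p$ was $O((p-1)^{-2})$. The main theorem of \cite{L2} is \eqref{main1} with $N$ restricted to a lacunary sequence, and with a constant depending on that sequence.
\end{itemize}

\subsection{Resolution of Conjecture 2. Further results}

The Main Theorem proves Conjecture 2. It removes the lacunarity hypothesis from \cite{L2}, and it upgrades the weak type bounds just quoted from \cite{DF} and \cite{OA} to strong type. Write $S_nf$ for the partial Fourier sums.

\begin{cor}\label{cor}
If $f\in L\log L$, then $\sup_n|S_nf|\in L^1$ and $S_nf\to f$ almost everywhere. For $0\le f\in L^1$, we have $\sup_n|S_nf|\in L^1$ if and only if $f\in L\log L$.
\end{cor}

The lacunary result has a Walsh counterpart \cite{L2}. The full result does not.

\begin{thm}\label{walsh}
Let $W_nf$ be the partial sums of the Walsh--Paley series. The operator $f\mapsto\sup_n|W_nf|$ is not bounded from $L(\log L)^a$ to $L^1$ for any $0<a<3/2$.
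\end{thm}

Our proof of the Main Theorem does not use the Carleson--Hunt theorem or any of the endpoint results above. It does borrow several devices. Linearization, mass and trees come from \cite{Fe,LT}. The representation of the Hilbert transform as an average of shifts is due to Petermichl \cite{Pe}, and is applied to this problem also in \cite{OA}. Chaining along stopping times is familiar from the theory of variational inequalities for martingales \cite{Le}. The iteration is inspired by density increment arguments on Bohr sets \cite{Bou}. Lie \cite{L2} predicted that additive combinatorics would be relevant, and the entropy method of \cite{OA} also exploits additive structure among frequencies.

\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{sdisc} introduces the model and states the Model Theorem.
\item Section \ref{sred} deduces the Main Theorem and Corollary \ref{cor} from it.
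\item Sections \ref{sthin} and \ref{smass} define thinness and the mass layers.
\item Section \ref{sprep} splits the Model Theorem into three statements and proves the Main Lemma.
\item Sections \ref{sL2}--\ref{sinc} prove these three statements.
\item Section \ref{sfin} contains final remarks and the proof of Theorem \ref{walsh}.
\end{itemize}

\section{Operator discretization}\label{sdisc}

We write $e_\xi(y):=e^{2\pi i\xi y}$ for $\xi\in\R$. Constants implied by $\lesssim$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise.

Let $\D_k$ be the partition of $[0,1)$ into half-open intervals of length $3^{-k}$, and let $J_k(x)\in\D_k$ contain $x$. Let $\E_k$ be the conditional expectation with respect to $\D_k$, and put $\Delta_k:=\E_{k+1}-\E_k$. Fix a depth $m\ge1$. Martingales and stopping times refer to the filtration $(\D_k)_{0\le k\le m}$. For a stopping time $\sigma$, the intervals $J_{\sigma(x)}(x)$ partition $[0,1)$, and $\E_\sigma$ averages over them.

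\begin{defn}[\textsf{Shift}]
A \emph{shift} is a sequence of operators
\[
H_k\phi(y)=\int K_k(y,x)\phi(x)\,dx,\qquad 0\le k<m,
\]
with real kernels such that:
\begin{itemize}
\item $K_k(y,x)=0$ unless $J_k(x)=J_k(y)$, and $|K_k|\le3^k$;
\item $K_k$ is constant on $J\times J'$ for all $J,J'\in\D_{k+1}$;
\item $K_k$ has integral zero in each variable.
\end{itemize}
\end{defn}

Let $H_k^*$ be the transpose of $H_k$. Both $H_k\phi$ and $H_k^*\phi$ are martingale differences. They are bounded pointwise by $\E_k|\phi|$ and by $\E_k|\Delta_k\phi|$.

Let $\g=(g_\xi)$ be a family of functions on $[0,1)$, indexed by a finite set of real frequencies, and put $|\g|:=\sum_\xi|g_\xi|$. The \emph{model sums} are
\begin{equation}\label{model}
d_k:=\sum_\xi e_\xi\,H_kg_\xi,\qquad U_k:=\sum_{j<k}d_j\quad(0\le k\le m).
\end{equation}
If $|\g|\le1$, then $|d_k|\le1$.

\begin{modelthm}
There are absolute constants $c,C>0$ such that, for every shift and every $\g$ with $|\g|\le1$,
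\[
|\{|U_m|>\lambda\}|\le Ce^{-c\lambda}\qquad(\lambda>0).
\]
\end{modelthm}

\begin{obs}\label{inv}
(a) If $\sigma$ is a stopping time, then $(\one_{\{k<\sigma\}}H_k)_k$ is a shift, and its final model sum is $U_\sigma$.

(b) Let $I\in\D_j$, $j<m$. The increasing affine map of $I$ onto $[0,1)$ turns $(H_k)_{k\ge j}$ into a shift of depth $m-j$, and turns the functions $(U_k-U_j)|_I$ into model sums for it. The frequencies are multiplied by $|I|$, and the $g_\xi$ by unimodular constants.
\end{obs}

We use two classical martingale estimates. Let $1<q<\infty$ and $I\in\D_j$. First,
\begin{equation}\label{doob}
\Big\|\max_n\Big|\sum_{j\le k<n}H_k^*\psi\Big|\Big\|_{L^q(I)}\lesssim_q\|\psi\|_{L^q(I)}.
\end{equation}
This follows from $|H_k^*\psi|\le\E_k|\Delta_k\psi|$ by Doob's maximal inequality, Burkholder's square function inequality, and Stein's inequality
\[
\Big\|\Big(\sum_k|\E_k\phi_k|^2\Big)^{1/2}\Big\|_q\lesssim_q\Big\|\Big(\sum_k|\phi_k|^2\Big)^{1/2}\Big\|_q;
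\]
see \cite{Pi}. Second, for a martingale $u=(u_k)$ put
\[
\Var(u;j,k):=\max_{j\le k_0<\dots<k_r\le k}\Big(\sum_i|u_{k_i}-u_{k_{i-1}}|^3\Big)^{1/3}.
\]
L\'epingle's inequality \cite{Le} states that
\begin{equation}\label{lep}
\|\Var(u;j,m)\|_{L^q(I)}\lesssim_q\|u_m-u_j\|_{L^q(I)}.
\end{equation}
We also need a standard form of the John--Nirenberg lemma.

\begin{lem}\label{JN}
For $0\le j\le k\le m$, let $Z_{j,k}\ge0$ be $\D_k$-measurable and nondecreasing in $k$. Assume that $Z_{j,j}=0$, that $Z_{i,k}\le Z_{i,j}+Z_{j,k}$, and that $\E_jZ_{j,m}\le1$ for all $j$. Then $\|Z_{0,m}\|_q\lesssim q$ for $q\ge1$.
\end{lem}

\begin{proof}
Every interval has three children, so $Z_{j,j+1}\le3$. Put $\sigma_0=0$, and let $\sigma_{n+1}$ be the first $k>\sigma_n$ with $Z_{\sigma_n,k}>2$. Given that $\sigma_n$ exists, $\sigma_{n+1}$ exists with conditional probability at most $1/2$, and then $Z_{\sigma_n,\sigma_{n+1}}\le5$. Hence $|\{Z_{0,m}>5n\}|\le2^{-n}$.
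\end{proof}

\section{Reducing the Main Theorem to the Model Theorem. Sharpness}\label{sred}

In this section we assume the Model Theorem.

\subsection{Bounds for the model}

We first show that, for arbitrary $\g$,
\begin{equation}\label{Lq}
\|U_m\|_q\lesssim q\,\||\g|\|_q\qquad(2\le q<\infty).
\end{equation}
Let $\langle S\rangle$ be the average of $|\g|$ on an interval $S$, and let $\g^*:=\max_{k\le m}\E_k|\g|$. Define principal intervals as follows. The first is $[0,1)$. The successors of a principal interval $S$ are the maximal $J\in\bigcup_{k\le m}\D_k$ with $J\subset S$ and $\langle J\rangle>4\langle S\rangle$.

For a principal $S\in\D_j$, define $\sigma$ on $S$ to be the generation of the successor containing the point, or $m$ if there is none. Put $U^S:=\one_S(U_\sigma-U_j)$, so that $U_m=\sum_SU^S$. Replacing each $g_\xi$ by $\E_\sigma g_\xi$ on $S$ does not change $U^S$, and $\E_\sigma|\g|\le12\langle S\rangle$ there. By Observation \ref{inv} and the Model Theorem,
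\[
\|U^S\|_{L^{2q}(S)}\lesssim q\,\langle S\rangle\,|S|^{1/(2q)}.
\]

Let $S^{(n)}$ consist of the points of $S$ that lie in exactly $n$ principal intervals strictly contained in $S$. For fixed $n$ these sets are disjoint. Moreover $\g^*\ge4^n\langle S\rangle$ on $S^{(n)}$, and $|S^{(0)}|\ge\frac34|S|$. Two applications of Cauchy--Schwarz give
\begin{align*}
\Big\|\sum_SU^S\one_{S^{(n)}}\Big\|_q^q
&\le(Cq)^q\Big(\sum_S\langle S\rangle^q|S|\Big)^{1/2}\Big(\sum_S\langle S\rangle^q|S^{(n)}|\Big)^{1/2}\\
&\le2\,(Cq2^{-n})^q\,\|\g^*\|_q^q .
\end{align*}
Since $\|\g^*\|_q\le2\||\g|\|_q$, taking $q$-th roots and summing over $n$ proves \eqref{Lq}.

For a finite set $\Xi\subset\R$, put
\[
\mathcal Mf:=\max_{\xi\in\Xi}\Big|\sum_kH_k^*(e_\xi f)\Big|.
\]
Given $\phi\ge0$, choose at each point a maximizing frequency and a unimodular factor. This produces $\g$ with $|\g|=\phi$ and $\int\phi\,\mathcal Mf=\int fU_m$. If $\phi=1$, the Model Theorem bounds the decreasing rearrangement of $|U_m|$ by $C\log(e/t)$. For general $\phi$ we use \eqref{Lq}. We obtain
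\begin{equation}\label{Mbounds}
\|\mathcal Mf\|_1\lesssim\|f\|_{L\log L},\qquad \|\mathcal Mf\|_p\lesssim(p-1)^{-1}\|f\|_p\quad(1<p\le2).
\end{equation}

\subsection{Averaging}

For $u,v\in[0,1)$, let $\mathsf K(u,v)\in\{-1,0,1\}$ be congruent to $\lfloor3u\rfloor-\lfloor3v\rfloor$ modulo $3$. Extend $\mathsf K$ by zero to $\R^2$. The function $\psi(t):=\int\mathsf K(v+t,v)\,dv$ is odd, bounded by $1$ and supported in $[-1,1]$. Also $\int_0^1\psi=(1+1-1)/9=1/9$.

For $a\in\R$, $1\le L\le3$ and $l=3^{-k}L$, set
\[
K_k^{a,L}(y,x):=\frac1l\sum_{n=0}^{3^k-1}\mathsf K\Big(\frac{y-a}l-n,\ \frac{x-a}l-n\Big).
\]
After rescaling $[a,a+L)$ to $[0,1)$, these kernels form a shift. With $t=y-x$ we have $L^{-1}\int_\R K_k^{a,L}(y,x)\,da=l^{-1}\psi(t/l)$. Therefore
\[
\int_1^3\!\int_\R\sum_{k<m}K_k^{a,L}(y,x)\,\frac{da\,dL}{L^2}
=\int_{3^{1-m}}^3\psi\Big(\frac tl\Big)\frac{dl}{l^2}
=\frac1t\int_{|t|/3}^{3^{m-1}|t|}\psi=:\Theta_m(t).
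\]
The kernels $\Theta_m$ are odd, supported in $[-3,3]$ and bounded by $1/|t|$. They converge pointwise to a kernel that differs from $\frac\pi9\cot(\pi t)\one_{|t|\le1/2}$ by a bounded function.

Let $f$ be smooth and $1$-periodic, and let $\CC_\Xi$ be the Carleson operator with $N$ restricted to a finite set $\Xi$. Let $\mathcal M_m^{a,L}$ be the analogue of $\mathcal M$ for the kernels $K_k^{a,L}$, $k<m$, and the frequencies $-\Xi$. For $x\in[0,1]$ only $a\in[-3,1]$ contribute, so
\[
\CC_\Xi f(x)\lesssim\|f\|_1+\liminf_{m\to\infty}\int_1^3\!\int_{-3}^1\mathcal M_m^{a,L}f(x)\,da\,dL .
\]
By Fatou's lemma, Minkowski's inequality and \eqref{Mbounds}, $\CC_\Xi f$ satisfies \eqref{main1} and \eqref{main2}, uniformly in $\Xi$.

Smooth functions are dense in $L\log L$ and in $L^p$, and $\CC_\Xi$ is continuous from $L^1$ to convergence in measure. The bounds thus extend to all $f$. Letting $\Xi$ increase to $\Z$ proves \eqref{main1} and \eqref{main2}.

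\subsection{Sharpness and Corollary \ref{cor}}

The Dirichlet kernel equals $\sin(2\pi nt)\cot(\pi t)+\cos(2\pi nt)$. Hence $\sup_n|S_nf|\le\CC f+\|f\|_1$. Together with \eqref{main1} and the density of trigonometric polynomials, this gives the first assertion of Corollary \ref{cor}.

For $f\ge0$, the function $\sup_n|S_nf|$ dominates all Fej\'er means, and hence a constant multiple of the Hardy--Littlewood maximal function. By Stein's theorem \cite{St}, that maximal function is integrable only if $f\in L\log L$. This completes Corollary \ref{cor} and proves that \eqref{main1} is sharp. Finally, $\CC$ dominates the conjugate function operator, whose norm on $L^p$ has order $(p-1)^{-1}$.

\section{Thin sequences of sets}\label{sthin}

For an interval $J$, let $A(J)$ be the space of functions on $J$ of the form $\beta=\sum_nc_ne_{\xi_n}$, with $\xi_n\in\R$ and $\sum_n|c_n|<\infty$. The norm $\|\beta\|_{A(J)}$ is the infimum of $\sum_n|c_n|$ over all such representations.

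This norm dominates the supremum norm and decreases under restriction. It is invariant under multiplication by $e_\xi$ and under affine changes of variable. Expansion in a cosine series gives, for smooth $\beta$,
\begin{equation}\label{sob}
\|\beta\|_{A(J)}\lesssim|J|^{-1/2}\big(\|\beta\|_{L^2(J)}+|J|\,\|\beta'\|_{L^2(J)}\big).
\end{equation}

\begin{defn}[\textsf{Thinness}]\label{thin}
A decreasing sequence $E_0\supset E_1\supset\dots\supset E_m$ of measurable subsets of $[0,1)$ is \emph{$\Phi$-thin} if
\begin{equation}\label{thineq}
\int_{J\cap E_k}|\beta|^5\le\Phi\,\|\beta\|_{A(J)}^4\,|J|^{1/2}\,\|\beta\|_{L^2(J)}
\end{equation}
for all $0\le k\le m$, all $J\in\D_k$ and all $\beta\in A(J)$.
\end{defn}

Every decreasing sequence is $1$-thin. Taking $\beta=1$ shows that a $\Phi$-thin sequence has $|E_0|\le\Phi$. Thinness is preserved by the rescaling in Observation \ref{inv}(b).

\section{Tile discretization: mass layers and trees}\label{smass}

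Let $|\g|\le1$, and let $\ell\ge0$ be an integer. A pair $(I,\eta)$, with $I\in\bigcup_{k<m}\D_k$ and $\eta\in\R$, is \emph{$\ell$-heavy} if
\[
\frac1{|I|}\int_I\ \sum_{|\xi-\eta|\le2^\ell/|I|}|g_\xi|>2^{-\ell}.
\]
Let $\tau_\ell(x,\xi)$ be the least $k<m$ for which there is an $\ell$-heavy pair $(I,\eta)$ with
\[
J_k(x)\subset I,\qquad|\xi-\eta|\le2^\ell3^k .
\]
Put $\tau_\ell(x,\xi)=m$ if there is no such $k$.

No pair is $0$-heavy, so $\tau_0=m$. An $\ell$-heavy pair is $(\ell+1)$-heavy, so $\tau_{\ell+1}\le\tau_\ell$. If $\|g_\xi\|_1>0$, then $([0,1),\xi)$ is $\ell$-heavy for all large $\ell$, and $\tau_\ell(\cdot,\xi)=0$ for these $\ell$.

\begin{defn}[\textsf{Mass layers}]
Let $\RR^\ell(x,\xi)$ be the interval of integers $k$ with $\tau_{\ell+1}(x,\xi)\le k<\tau_\ell(x,\xi)$. Put
\[
g^\ell_{\xi,k}(x):=g_\xi(x)\one_{\{k\in\RR^\ell(x,\xi)\}},\qquad
d_k^\ell:=\sum_\xi e_\xi H_kg^\ell_{\xi,k},\qquad
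U_k^\ell:=\sum_{j<k}d_j^\ell .
\]
\end{defn}

Thus $U_k=\sum_{\ell\ge0}U_k^\ell$, with finitely many nonzero terms. The ranges $\RR^\ell$ depend only on the moduli $|g_\xi|$, and not on the shift.

\begin{lem}[\textsf{Trees}]\label{trees}
For each $\ell$ there is a finite family $\T$ of pairs $T=(I_T,\eta_T)$, with $I_T\in\bigcup_{k<m}\D_k$, such that
\begin{equation}\label{count}
\sum_{T\in\T}|I_T|\le2^{\ell+1}\||\g|\|_1 .
\end{equation}
Moreover, to each $(x,\xi)$ with $\RR^\ell(x,\xi)\ne\emptyset$ one can measurably assign $T=T(x,\xi)\in\T$ so that $J_k(x)\subset I_T$ for all $k\in\RR^\ell(x,\xi)$, and
\begin{equation}\label{round}
\sum_{k\in\RR^\ell(x,\xi)}\min\big(1,\,3^{-k}|\xi-\eta_T|\big)\lesssim\ell+1 .
\end{equation}
\end{lem}

\begin{proof}
Put $L=2^{\ell+1}$. To an $(\ell+1)$-heavy pair $(I,\eta)$ attach the rectangle $I\times[\eta-L/|I|,\eta+L/|I|]$. For $k=0,1,\dots,m-1$ in turn, select such pairs with $I\in\D_k$ one at a time, for as long as the new rectangle can be chosen disjoint from all those already selected.

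Each rectangle has mass greater than $|I|/L$ for the measure $\sum_\xi|g_\xi(x)|\,dx\otimes\delta_\xi$. Hence the process ends, and \eqref{count} holds. By construction, for each $(\ell+1)$-heavy $(I,\eta)$ there is a selected $T$ with $I\subset I_T$ and $|\eta-\eta_T|\le2L/|I|$.

If $\RR^\ell(x,\xi)\neq\emptyset$, its least element is $k_0=\tau_{\ell+1}(x,\xi)<m$. So some selected $T$ satisfies $J_{k_0}(x)\subset I_T$ and $|\xi-\eta_T|\le3L\,3^{k_0}$. Let $T(x,\xi)$ be the first such $T$. Then \eqref{round} follows by summing over $k\ge k_0$.
\end{proof}

\section{Preparations: subdividing the Model Theorem}\label{sprep}

\subsection{The key statements}

In the next three theorems the shift is arbitrary and $|\g|\le1$. Each theorem is used to prove the following one.

\begin{thm}\label{tL2}
For every $\ell\ge0$ and every stopping time $\sigma$,
\[
\|U_\sigma^\ell\|_2^2\lesssim2^{-\ell/2}\,\||\g|\|_1 .
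\]
\end{thm}

\begin{thm}\label{tmax}
Let $(E_k)$ be $\Phi$-thin, let $0\le n\le m$, and let $\mu>0$. Let $\alpha=\sum_\gamma a_\gamma e_\gamma$ be a trigonometric polynomial with $\sum_\gamma|a_\gamma|\le1$. Assume that $\sum_{\gamma\in\Omega}|a_\gamma|\le\mu$ for every half-open interval $\Omega$ of length $3^n$. Then
\[
\int\max_{k\le n}\big(|\alpha U_k|^5\one_{E_k}\big)\lesssim\Phi\,\mu^{1/2}.
\]
\end{thm}

\begin{thm}\label{tinc}
There is an absolute constant $\Lambda$ with the following property. If $(E_k)$ is $\Phi$-thin and
\[
F:=\bigcup_{k\le m}\big(E_k\cap\{|U_k|>\Lambda\}\big),
\]
then every $\beta\in A([0,1))$ satisfies
\[
\int_F|\beta|^5\le\tfrac12\,\Phi\,\|\beta\|_{A([0,1))}^4\,\|\beta\|_2 .
\]
\end{thm}

\begin{proof}[Proof of the Model Theorem, assuming Theorem \ref{tinc}]
For $\lambda\ge0$ put
\[
E_k(\lambda):=\Big\{\max_{k\le i\le m}|U_m-U_i|>\lambda\Big\}.
\]
These sets decrease in $k$, and $E_m(\lambda)=\emptyset$. Let $\lambda':=\lambda+2\Lambda+1$. We claim that if $(E_k(\lambda))_k$ is $\Phi$-thin, then $(E_k(\lambda'))_k$ is $\Phi/2$-thin.

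Let $I\in\D_j$, $j<m$, and let $y\in I\cap E_j(\lambda')$. Choose $i\ge j$ with $|U_m-U_i|(y)>\lambda'$. Let $k$ be the largest index with $|U_m-U_k|(y)>\lambda$. Then $i\le k<m$. Since $|d_k|\le1$, we have $|U_m-U_k|(y)\le\lambda+1$, and hence $|U_k-U_i|(y)>2\Lambda$.

So one of $|U_k-U_j|(y)$ and $|U_i-U_j|(y)$ exceeds $\Lambda$, while $y\in E_k(\lambda)\subset E_i(\lambda)$. We have shown that
\[
I\cap E_j(\lambda')\subset\bigcup_{k\ge j}\big(I\cap E_k(\lambda)\cap\{|U_k-U_j|>\Lambda\}\big).
\]
Theorem \ref{tinc}, rescaled to $I$, gives \eqref{thineq} for $I\cap E_j(\lambda')$ with constant $\Phi/2$. This proves the claim.

The sequence $(E_k(0))_k$ is $1$-thin. By induction, $|E_0(n(2\Lambda+1))|\le2^{-n}$ for all $n\geq 0$. Since $\{|U_m|>\lambda\}\subset E_0(\lambda)$, the theorem follows.
\end{proof}

\subsection{The Main Lemma}

The following lemma extends \eqref{thineq} from a single test function to a sequence of them.

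\begin{mainlem}
Let $V_0=0,V_1,\dots,V_m$ be functions on $[0,1)$ such that $V_k|_J\in A(J)$ for all $J\in\D_k$. Put
\[
\mathcal V_k(y):=\max_{0\le k_0<\dots<k_r\le k}\Big(\sum_i\|V_{k_i}-V_{k_{i-1}}\|^3_{A(J_{k_i}(y))}\Big)^{1/3}.
\]
Assume that $\|\mathcal V_m\|_9\le A_0$, and that $\|V_\sigma\|_2\le B_0$ for every stopping time $\sigma$. If $(E_k)$ is $\Phi$-thin, then
\[
\int\max_k\big(|V_k|^5\one_{E_k}\big)\lesssim\Phi\,A_0^4\,B_0 .
\]
\end{mainlem}

\begin{proof}
By homogeneity we may take $A_0=1$. The sequence $w_k:=\mathcal V_k^3$ is adapted and nondecreasing, and $|\{w_m\ge u\}|\le u^{-3}$. Also
\begin{equation}\label{control}
\|V_k-V_i\|^3_{A(J_k(y))}\le w_k(y)-w_i(y)\qquad(i\le k).
\end{equation}
Let $\sigma(u)$ be the first $k$ with $w_k\ge u$, or $m$ if there is none.

For $j\in\Z$ and $n\ge0$, write $u=2n\,2^j$ and $u'=u+2^j$, and set
\[
D_{j,n}:=V_{\sigma(u')}-V_{\sigma(u)},\qquad Y_{j,n}:=\{u'\le w_{\sigma(u')}<u'+2^j\}.
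\]
The set $Y_{j,n}$ has measure at most $\min(1,u'^{-3})$, and it is a union of stopping intervals $J$ of $\sigma(u')$. On each of these, $\sigma(u)$ is constant, and \eqref{control} gives $\|D_{j,n}\|^3_{A(J)}\le2^{j+1}$.

Let $Y'_{j,n}$ be the set of $y\in Y_{j,n}$ with $y\in E_{\sigma(u')(y)}$. Apply \eqref{thineq} on each $J$ and sum by Cauchy--Schwarz. This yields
\[
\int_{Y'_{j,n}}|D_{j,n}|^5\lesssim\Phi\,2^{4j/3}\min(1,u'^{-3/2})\,B_0 .
\]
Summing over $n$, we find that $Q_j:=\sup_n|D_{j,n}|\one_{Y'_{j,n}}$ satisfies
\[
\|Q_j\|_5^5\lesssim\Phi B_0\min(2^{j/3},2^{-j/6}).
\]
It remains to prove that $|V_k|\one_{E_k}\le\sum_{j\in\Z}Q_j$ for every $k$.

Fix $y\in E_k$ and put $u_j:=2^j\lfloor2^{-j}w_k(y)\rfloor$. All quantities below are evaluated at $y$. We have $\sigma(u_j)\le k$. For large $j$ we have $u_j=0$, so $V_{\sigma(u_j)}=0$. For very negative $j$ we have $w_{\sigma(u_j)}=w_k$, so $V_{\sigma(u_j)}=V_k$ by \eqref{control}.

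If $u_j\ne u_{j+1}$, then $u_{j+1}=2n\,2^j$ and $u_j=u_{j+1}+2^j$ for some $n\ge0$. In that case $u_j\le w_{\sigma(u_j)}\le w_k<u_j+2^j$ and $y\in E_k\subset E_{\sigma(u_j)}$. So $y\in Y'_{j,n}$, and $|V_{\sigma(u_j)}-V_{\sigma(u_{j+1})}|\le Q_j$. Telescoping completes the proof.
\end{proof}

\section{Proof of Theorem \ref{tL2}}\label{sL2}

By Observation \ref{inv}(a), it suffices to estimate $U_m^\ell$. We fix $\ell$, drop it from the notation, and put $\delta:=2^{-\ell}$. With $f_k:=d_k+2\sum_{i>k}d_i$, we have
\begin{equation}\label{TT}
\|U_m\|_2^2=\operatorname{Re}\sum_k\int d_k\overline{f_k}.
\end{equation}

\subsection{A layer is small near every frequency}

\begin{lem}\label{size}
For every $\eta\in\R$ and every $j$,
\[
\E_j\sum_{k\ge j}|\Delta_k(e_{-\eta}f_k)|^2\lesssim\delta^2 .
\]
\end{lem}

\begin{proof}
Let $\sigma(x)$ be the least $k<m$ such that $(J_k(x),\eta)$ is $\ell$-heavy, or $m$ if there is none. This is a stopping time. Put
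\[
G(x):=\one_{\{\sigma(x)\ge1\}}\sum_{|\xi-\eta|\le2^\ell3^{\sigma(x)-1}}|g_\xi(x)| .
\]
The parent of a stopping interval does not form an $\ell$-heavy pair with $\eta$. Hence $\E_\sigma G\le3\delta$. The definition of $\tau_\ell$ shows that
\begin{equation}\label{before}
k\in\RR(x,\xi)\ \text{ and }\ |\xi-\eta|\le2^\ell3^k\quad\Longrightarrow\quad k<\sigma(x).
\end{equation}
In the situation of \eqref{before}, the frequency $\xi$ is therefore counted in $G(x)$.

Let $\theta(t):=\min(t,1/t)$, and define
\[
\rho_k:=\sum_\xi|g_{\xi,k}|\,\theta(3^{-k}|\xi-\eta|),\qquad b_k:=\E_k\rho_k,\qquad
\phi_k:=\sum_{|\xi-\eta|\le3^k}e_{\xi-\eta}\,g_{\xi,k}.
\]
For fixed $\xi$, the numbers $\theta(3^{-k}|\xi-\eta|)$ have sum $O(1)$. Those with $|\xi-\eta|>2^\ell3^k$ have sum $O(\delta)$. By \eqref{before},
\[
\sum_{k\ge j}\rho_k\lesssim G\one_{\{\sigma>j\}}+\delta,\qquad\text{so that}\qquad\E_j\sum_{k\ge j}b_k\lesssim\delta .
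\]
Since this holds for all $j$,
\begin{equation}\label{b2}
\E_j\Big(\sum_{k\ge j}b_k\Big)^2\le2\,\E_j\sum_{k\ge j}b_k\,\E_k\sum_{i\ge k}b_i\lesssim\delta^2 .
\end{equation}

Next we show that
\begin{equation}\label{phi2}
\E_j\sum_{k\ge j}|H_k\phi_k|^2\lesssim\delta^2 .
\end{equation}
Let $I\in\D_j$ and $\psi\in L^2(I)$, and put $M:=\max_{n\le\sigma}|\sum_{j\le k<n}H_k^*\psi|$. This function is constant on the stopping intervals of $\sigma$. For each $(x,\xi)$, the indices $k\ge j$ for which $\xi$ contributes to $\phi_k(x)$ form an interval. By \eqref{before}, this interval lies in $[j,\sigma(x))$. Using \eqref{doob}, we get
\[
\Big|\int_I\psi\sum_{k\ge j}H_k\phi_k\Big|\le2\int_IGM\le6\delta\int_IM\lesssim\delta\,|I|^{1/2}\|\psi\|_2 .
\]
The $H_k\phi_k$ are orthogonal on $I$, so \eqref{phi2} follows by duality.

If $J_k(x)=J_k(y)$ and $\zeta\in\R$, then
\[
\E_{k+1}e_\zeta(y)=e_\zeta(x)\one_{\{|\zeta|\le3^k\}}+O\big(\theta(3^{-k}|\zeta|)\big).
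\]
Each $H_kg_{\xi,k}$ is $\D_{k+1}$-measurable. It follows that $\E_{k+1}(e_{-\eta}d_k)=H_k\phi_k+O(b_k)$. Consequently,
\[
p_k:=\E_k(e_{-\eta}d_k)=O(b_k),\qquad\Delta_k(e_{-\eta}d_k)=H_k\phi_k+O(b_k).
\]
For $i>k$ we have $\Delta_k(e_{-\eta}d_i)=\Delta_kp_i$, while $\Delta_kp_i=0$ for $i\le k$. Thus, for $k\ge j$,
\[
\Delta_k(e_{-\eta}f_k)=H_k\phi_k+O(b_k)+2\Delta_k\sum_{i\ge j}p_i .
\]
The lemma now follows from \eqref{b2}, \eqref{phi2} and the orthogonality of the $\Delta_k$.
\end{proof}

\subsection{Summation over the trees}

Define
\[
c_k(x,\eta):=\int K_k(y,x)\,e_\eta(y-x)\,\overline{f_k(y)}\,dy=e_{-\eta}(x)\,H_k^*(e_\eta\overline{f_k})(x).
\]
Since $|c_k(\cdot,\eta)|\le\E_k|\Delta_k(e_{-\eta}f_k)|$, Lemma \ref{size} gives, for all $\eta$,
\begin{equation}\label{ck}
|c_k(x,\eta)|\lesssim\delta,\qquad\E_j\sum_{k\ge j}|c_k(\cdot,\eta)|^2\lesssim\delta^2 .
\end{equation}
As a function of $\eta$, $c_k(x,\eta)$ is the Fourier transform of a function supported in $[-3^{-k},3^{-k}]$. Bernstein's inequality therefore gives
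\begin{equation}\label{bern}
|c_k(x,\xi)-c_k(x,\eta)|\lesssim\delta\min(1,3^{-k}|\xi-\eta|).
\end{equation}

The right side of \eqref{TT} is the real part of
\[
\sum_\xi\int g_\xi(x)\,e_\xi(x)\sum_{k\in\RR(x,\xi)}c_k(x,\xi)\,dx .
\]
Replace $c_k(x,\xi)$ by $c_k(x,\eta_T)$, where $T=T(x,\xi)$. By \eqref{bern} and \eqref{round}, the error is $O((\ell+1)\delta\||\g|\|_1)$.

For $T\in\T$ with $I_T\in\D_j$, put
\[
G_T(x):=\sum_{\xi:\,T(x,\xi)=T}|g_\xi(x)|,\qquad
M_T:=\one_{I_T}\max_n\Big|\sum_{j\le k<n}c_k(\cdot,\eta_T)\Big| .
\]
The functions $e_{\eta_T}c_k(\cdot,\eta_T)$ are martingale differences. By Doob's inequality and \eqref{ck}, $\|M_T\|_2\lesssim\delta|I_T|^{1/2}$. Also $\sum_TG_T^2\le|\g|^2\le|\g|$. By \eqref{count}, the main term is at most
\[
2\sum_T\int G_TM_T\lesssim\delta\,\||\g|\|_1^{1/2}\Big(\sum_T|I_T|\Big)^{1/2}\lesssim2^{-\ell/2}\||\g|\|_1 .
\]
This proves Theorem \ref{tL2}.\qed

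\section{Proof of Theorem \ref{tmax}}\label{smax}

The case $n=0$ is trivial. After discarding the $H_k$ with $k\ge n$, we may assume that $n=m$. The starting point is the identity
\begin{equation}\label{translate}
\alpha\,d_k=\sum_\xi e_\xi\,H_kh_\xi,\qquad h_\xi:=\sum_\gamma a_\gamma\,g_{\xi-\gamma}.
\end{equation}
Partition $\R$ into half-open intervals $\Omega$ of length $3^m$, and put $\h^\Omega:=(h_\xi)_{\xi\in\Omega}$. The hypotheses on $\alpha$ give
\begin{equation}\label{hbounds}
|\h^\Omega|\le\mu,\qquad\sum_\Omega|\h^\Omega|\le1 .
\end{equation}
Apply Section \ref{smass} separately to each family $\mu^{-1}\h^\Omega$. This defines $\RR^\ell(x,\xi)$ for all $\xi$. Set
\[
h^\ell_{\xi,k}(x):=h_\xi(x)\one_{\{k\in\RR^\ell(x,\xi)\}},\qquad
V_k^\ell:=\sum_{i<k}\sum_\xi e_\xi H_ih^\ell_{\xi,i}.
\]
Then $\alpha U_k=\sum_\ell V_k^\ell$. We will verify the hypotheses of the Main Lemma for $(V_k^\ell)_k$, with
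\begin{equation}\label{AB}
A_0\lesssim2^{\ell/32},\qquad B_0\lesssim2^{-\ell/4}\mu^{1/2}.
\end{equation}
Granting this, we obtain
\[
\big\|\max_k|V_k^\ell|\one_{E_k}\big\|_5^5\lesssim2^{-\ell/8}\,\Phi\,\mu^{1/2},
\]
and the theorem follows by the triangle inequality in $L^5$. From now on $\ell$ is fixed and omitted.

\subsection{The $L^2$ estimate}

For a stopping time $\sigma$, write $V_\sigma=\sum_\xi v_\xi e_\xi$, where $v_\xi:=\sum_{i<\sigma}H_ih_{\xi,i}$ is $\D_m$-measurable. For $t\in\R$ put
\[
W_t^\Omega(y):=\sum_{\xi\in\Omega}v_\xi(y)\,e_\xi(y+t).
\]
This is $\mu$ times the stopped $\ell$-th layer of the family $(\mu^{-1}e_\xi(t)h_\xi)_{\xi\in\Omega}$, because unimodular factors do not affect the layers. Theorem \ref{tL2} gives
\[
\|W_t^\Omega\|_2^2\lesssim2^{-\ell/2}\,\mu\,\||\h^\Omega|\|_1 .
\]
Fix an integrable $\omega_0\ge\one_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Let $\omega(t):=3^m\omega_0(3^mt)$. If $y+t\in J_m(y)$, then $V_\sigma(y+t)=\sum_\Omega W_t^\Omega(y)$. Hence
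\[
\E_m|V_\sigma|^2(y)\le\int\Big|\sum_\Omega W_t^\Omega(y)\Big|^2\omega(t)\,dt\le3\sum_\Omega\int|W_t^\Omega(y)|^2\,\omega(t)\,dt .
\]
The last step holds because the functions $t\mapsto W_t^\Omega(y)$ are orthogonal in $L^2(\omega)$ unless the intervals are equal or adjacent. Integrating in $y$ and using \eqref{hbounds} gives the bound for $B_0$.

\subsection{The estimate in the Wiener algebra}

Let $\T$ be the disjoint union, over $\Omega$, of the families given by Lemma \ref{trees}. Put
\[
\mathcal N:=\sum_{T\in\T}\one_{I_T},\qquad G_T(x):=\sum_{\xi:\,T(x,\xi)=T}|h_\xi(x)| .
\]
By \eqref{count} and \eqref{hbounds},
\begin{equation}\label{NG}
\|\mathcal N\|_1\le2^{\ell+1}/\mu,\qquad G_T\le\mu,\qquad\sum_TG_T\le1 .
\end{equation}
To each $T$ we attach the martingale
\[
u_{T,k}:=\sum_{i<k}H_i\phi_{T,i},\qquad
\phi_{T,i}(x):=\sum_{\xi:\,T(x,\xi)=T}e_{\xi-\eta_T}(x)\,h_{\xi,i}(x).
\]
It vanishes outside $I_T$.

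Writing $\eta=\eta_{T(x,\xi)}$, the value of $V_{i+1}-V_i-\sum_Te_{\eta_T}H_i\phi_{T,i}$ at $y$ is
\[
\sum_\xi\int K_i(y,x)\,h_{\xi,i}(x)\,e_{\xi-\eta}(x)\,e_\eta(y)\big[e_{\xi-\eta}(y-x)-1\big]\,dx .
\]
Let $J\in\D_{i+1}$. As a function of $y\in J$, the kernel is constant. When $J\subset J_i(x)$, the bracket has $A(J)$ norm $O(\min(1,3^{-i}|\xi-\eta|))$, by \eqref{sob} and the trivial bound $2$. The displayed function therefore has $A(J)$ norm $O(\E_i\rho_i)$, where now
\[
\rho_i(x):=\sum_\xi|h_{\xi,i}(x)|\min\big(1,3^{-i}|\xi-\eta_{T(x,\xi)}|\big).
\]
For $i\le k$, the function $u_{T,i}$ is constant on each interval of $\D_k$. Minkowski's inequality now gives
\begin{equation}\label{Vsplit}
\mathcal V_m\lesssim\sum_T\Var(u_T;0,m)+\sum_i\E_i\rho_i .
\end{equation}
By \eqref{round}, $\sum_i\rho_i\lesssim\ell+1$. Lemma \ref{JN}, applied to a multiple of $\sum_{j\le i<k}\E_i\rho_i$, shows that the second sum in \eqref{Vsplit} has $L^9$ norm $O(\ell+1)$.

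For the first sum, let $s:=32/31$, $I\in\D_j$ and $\psi\in L^{32}(I)$. Each $\RR(x,\xi)$ is an interval, so \eqref{doob} gives
\begin{align*}
\Big|\int_I\psi\,(u_{T,m}-u_{T,j})\Big|
&\le2\int_IG_T\max_r\Big|\sum_{j\le i<r}H_i^*\psi\Big|\\
&\lesssim\|G_T\|_{L^s(I)}\|\psi\|_{L^{32}(I)} .
\end{align*}
By duality and \eqref{lep}, $\E_j\Var(u_T;j,m)^s\lesssim\E_jG_T^s$. Put
\[
Z_{j,k}:=\Big(\sum_T\Var(u_T;j,k)^s\Big)^{1/s}.
\]
Then \eqref{NG} yields $\E_jZ_{j,m}^s\lesssim\mu^{s-1}$, and so $\E_jZ_{j,m}\lesssim\mu^{1/32}$. The family $Z_{j,k}$ is adapted, monotone and subadditive. Lemma \ref{JN} gives $\|Z_{0,m}\|_{18}\lesssim\mu^{1/32}$.

By H\"older's inequality, $\sum_T\Var(u_T;0,m)\le\mathcal N^{1/32}Z_{0,m}$. Hence
\[
\Big\|\sum_T\Var(u_T;0,m)\Big\|_9\le\|\mathcal N\|_1^{1/32}\,\|Z_{0,m}\|_{18}\lesssim2^{\ell/32}.
\]
This proves \eqref{AB}, and with it Theorem \ref{tmax}.\qed

\section{Proof of Theorem \ref{tinc}}\label{sinc}

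Let $\Lambda\ge4$ be a large constant, to be chosen at the end.

\subsection{Periodic test functions}

We first prove that, for $\alpha=\sum_{\gamma\in\Z}a_\gamma e_\gamma$,
\begin{equation}\label{periodic}
\int_F|\alpha|^5\lesssim\Lambda^{-3/2}\,\Phi\,\Big(\sum_\gamma|a_\gamma|\Big)^4\|\alpha\|_2 .
\end{equation}
By approximation and homogeneity, we may assume that $\alpha$ is a trigonometric polynomial with $\sum_\gamma|a_\gamma|=1$. Put $\mu:=\|\alpha\|_2^2$.

Call a triadic frequency interval $\Omega=[r3^k,(r+1)3^k)$, with $r\in\Z$ and $0\le k\le m$, \emph{dense} if $\sum_{\gamma\in\Omega}|a_\gamma|>\Lambda^5\mu$. Let $\kappa(\gamma)$ be the least $k$ such that $\gamma$ lies in a dense interval of length $3^k$. Put $\kappa(\gamma)=m+1$ if there is none.

We divide the scales into blocks. Put $k_0=0$. Given $k_i\le m$, let $k_{i+1}$ be the least $k\in(k_i,m]$ with
\[
\sum_{k_i<\kappa(\gamma)\le k}|a_\gamma|>1/\Lambda ,
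\]
or $m+1$ if there is none. The value $m+1$ is reached after at most $\Lambda+1$ steps. Thus $F$ is the union of at most $\Lambda+1$ sets
\[
F_i:=\bigcup_{k_i\le k<k_{i+1}}\big(E_k\cap\{|U_k|>\Lambda\}\big)\subset E_{k_i}.
\]
Fix $i$. Split $\alpha=\alpha_1+\alpha_2+\alpha_3$ according to whether $\kappa(\gamma)\le k_i$, or $k_i<\kappa(\gamma)<k_{i+1}$, or $\kappa(\gamma)\ge k_{i+1}$. Each part has $L^2$ norm at most $\mu^{1/2}$, and $A(J)$ norm at most $1$ on every $J$.

\medskip
\noindent\textsf{The term $\alpha_1$.} Write $k=k_i$. A triadic interval containing a dense one is dense. Hence $\alpha_1=\sum_\Omega\alpha_\Omega$, where $\Omega$ runs over the dense intervals of length $3^k$ and $\alpha_\Omega:=\sum_{\gamma\in\Omega}a_\gamma e_\gamma$. There are at most $(\Lambda^5\mu)^{-1}$ such intervals.

After modulating $\Omega$ to $[0,3^k)$, inequality \eqref{sob} and Parseval's identity give
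\[
\sum_{J\in\D_k}|J|\,\|\alpha_\Omega\|_{A(J)}^2\lesssim\|\alpha_\Omega\|_2^2 .
\]
Therefore
\[
\Big(\sum_{J\in\D_k}|J|\,\|\alpha_1\|_{A(J)}^2\Big)^{1/2}\lesssim\sum_\Omega\|\alpha_\Omega\|_2\le(\Lambda^5\mu)^{-1/2}\mu^{1/2}=\Lambda^{-5/2}.
\]
Now apply \eqref{thineq} at scale $k$, use $\|\alpha_1\|_{A(J)}^4\le\|\alpha_1\|_{A(J)}$, and sum by Cauchy--Schwarz:
\[
\int_{F_i}|\alpha_1|^5\le\Phi\sum_{J\in\D_k}\|\alpha_1\|_{A(J)}\,|J|^{1/2}\,\|\alpha_1\|_{L^2(J)}\lesssim\Lambda^{-5/2}\,\Phi\,\mu^{1/2}.
\]

\medskip
\noindent\textsf{The term $\alpha_2$.} By the choice of $k_{i+1}$, we have $\|\alpha_2\|_{A([0,1))}\le1/\Lambda$. Since $F_i\subset E_0$, inequality \eqref{thineq} gives
\[
\int_{F_i}|\alpha_2|^5\le\Lambda^{-4}\,\Phi\,\mu^{1/2}.
\]

\medskip
\noindent\textsf{The term $\alpha_3$.} Let $n=k_{i+1}-1$. No dense interval of length $3^n$ meets the spectrum of $\alpha_3$. So the coefficients of $\alpha_3$ have $\ell^1$ mass at most $2\Lambda^5\mu$ in any half-open interval of that length. By Theorem \ref{tmax},
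\begin{align*}
\int_{F_i}|\alpha_3|^5&\le\Lambda^{-5}\int\max_{k\le n}\big(|\alpha_3U_k|^5\one_{E_k}\big)\\
&\lesssim\Lambda^{-5}\,\Phi\,(\Lambda^5\mu)^{1/2}=\Lambda^{-5/2}\,\Phi\,\mu^{1/2}.
\end{align*}

Adding the three bounds and summing over $i$ proves \eqref{periodic}.

\subsection{General test functions}

Let $\beta\in A([0,1))$ have norm $1$. Since $|U_k|\le k$ and $\Lambda\ge4$, the set $F$ is empty if $m\le4$, and otherwise $F\subset E_4$. Let $J_-$ and $J_+$ be the first and last intervals of $\D_4$. By \eqref{thineq},
\[
\int_{F\cap(J_-\cup J_+)}|\beta|^5\le\tfrac29\,\Phi\,\|\beta\|_2 .
\]
Fix a smooth function $0\le\chi\le1$, compactly supported in $(0,1)$, that equals $1$ on $[0,1)\setminus(J_-\cup J_+)$. The Fourier coefficients of $\chi e_\xi$ on $[0,1)$ have $\ell^1$ norm $O(1)$, uniformly in $\xi\in\R$. The same is then true of $\alpha:=\chi\beta$. By \eqref{periodic},
\[
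\int_{F\setminus(J_-\cup J_+)}|\beta|^5\lesssim\Lambda^{-3/2}\,\Phi\,\|\beta\|_2 .
\]
For a sufficiently large absolute constant $\Lambda$, the two contributions add up to at most $\frac12\Phi\|\beta\|_2$. This proves Theorem \ref{tinc}, and completes the proofs of the Model Theorem and the Main Theorem.\qed

\section{Final remarks}\label{sfin}

1) Identity \eqref{translate} requires that the same shift act at every frequency. This fails for Walsh series. Let $r_j$, $j\ge0$, be the Rademacher functions. For $n=\sum_jn_j2^j$ with $n_j\in\{0,1\}$, put $w_n:=\prod_jr_j^{n_j}$. Let $D_j$ be the dyadic martingale difference corresponding to $r_j$. Paley's identity \cite{SWS} reads
\begin{equation}\label{paley}
W_nf:=\sum_{i<n}\langle f,w_i\rangle w_i=w_n\sum_jn_jD_j(w_nf).
\end{equation}
Here the martingale transform depends on the digits of the frequency. Known divergence examples for Walsh series, such as Bochkarev's \cite{Bo}, also make use of the binary structure of $n$. In the example below, a single choice of $K$ digits acts on $K$ consecutive blocks of scales.

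\begin{proof}[Proof of Theorem \ref{walsh}]
Fix an integer $K\ge2$. For $0\le j<K^2$, let $t_j=1$ if $j\equiv-1\pmod K$, and $t_j=K^{-1/2}$ otherwise. Put
\[
P_j:=\prod_{l<j}(1+t_lr_l),\qquad v_i:=\prod_{b=0}^Kr_{bK+i},\qquad f:=P_{K^2}\prod_{i=0}^{K-1}(1+v_i).
\]
The factors of $f$ are independent. So $f\ge0$, $\int f=1$ and $\int f^2\le(4e)^K$. Hence $\int_{\{f>e^u\}}f\le(4e)^Ke^{-u}$ for all $u$, which gives $\|f\|_{L(\log L)^a}\lesssim_aK^a$.

Put $X_i:=\sum_{b=0}^KD_{bK+i}f$ for $0\le i<K$. For any $B\subset\{0,\dots,K-1\}$, the Walsh function $w_n=\prod_{i\in B}v_i$ equals $1$ wherever $f\ne0$. By \eqref{paley}, $|W_nf|=|\sum_{i\in B}X_i|$. The $X_i$ are real, so
\[
\sup_n|W_nf|\ge\frac12\sum_{i<K}|X_i| .
\]

For $0\le b<K$, let $\Gamma_b$ be the set where $r_{cK+K-1}=1$ for all $0\le c<b$, and $r_{bK+K-1}=-1$. These sets are disjoint. On $\Gamma_b$ we have $D_jf=0$ for $j\ge(b+1)K$. Also $D_jf=t_jr_jP_j$ for $j<K^2$. For $i\le K-2$, it follows that
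\begin{align*}
\int_{\Gamma_b}r_{bK+i}X_i&=K^{-1/2}\sum_{c\le b}\int_{\Gamma_b}r_{bK+i}\,r_{cK+i}\,P_{cK+i}\\
&=K^{-1/2}\int_{\Gamma_b}P_{bK+i}=\tfrac12K^{-1/2}.
\end{align*}
The terms with $c<b$ vanish because $r_{bK+i}$ is independent of the other factors and of $\Gamma_b$. Summing over $b$ gives $\|X_i\|_1\ge\frac12K^{1/2}$. Therefore
\[
\big\|\sup_n|W_nf|\big\|_1\ge\tfrac14(K-1)K^{1/2}.
\]
Letting $K\to\infty$ proves the theorem.
\end{proof}

2) By Theorem \ref{walsh} and \cite{Sj}, the critical exponent $a$ for the Walsh bound $L(\log L)^a\to L^1$ lies in $[3/2,2]$. We do not determine it.

3) Conjecture 1 remains open. Our argument gives no weak type bound on any space larger than $L\log L$.

\end{document}
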